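\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}{Problem}

\def\Gal{{\rm Gal}} \def\St{{\rm St}} \def\PGL{{\rm PGL}}
\def\PP{\mathbb{P}} \def\ZZ{\mathbb{Z}} \def\QQ{\mathbb{Q}} \def\FF{\mathbb{F}}
\def\kb{\overline{k}} \def\calm{\mathcal{M}} \def\dT{\partial T}

\begin{document}

\title[Invariable generation of iterated monodromy groups]{Invariable generation and maximal subgroups of profinite iterated monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A profinite group is finitely invariably generated if it has a finite subset which still generates it after each element is replaced by an arbitrary conjugate. Hlushchanka, Lukina and Wardell asked whether the geometric and arithmetic iterated monodromy groups of every postcritically finite rational map over a number field have this property. For the geometric group this was known for quadratic maps, unicritical polynomials and a class of cubic polynomials. We show that the answer is yes, for both groups and in every degree (see Theorem~\ref{main}). The proof reduces all maximal open subgroups of these groups to a finite list (see Theorem~\ref{max}). The same reduction shows that the arithmetic group is unchanged by specialization at a set of base points of density one (see Theorem~\ref{spec}).
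\end{abstract}
\maketitle

\section{Introduction}
Subgroups of profinite groups are always closed in this paper. Generation and derived subgroups are meant topologically.

A subset $\Sigma$ of a profinite group $\Gamma$ \emph{invariably generates} $\Gamma$ if $\{\sigma^{a_\sigma}\mid\sigma\in\Sigma\}$ generates $\Gamma$ for every choice of elements $a_\sigma\in\Gamma$. Equivalently, every maximal open subgroup misses the conjugacy class of some $\sigma\in\Sigma$. If $\Sigma$ can be taken finite, $\Gamma$ is \emph{finitely invariably generated}.

Let $k$ be a number field and let $f\in k(x)$ have degree $d\geqslant2$. We assume that $f$ is \emph{postcritically finite} (PCF), that is, the set
$P=\{f^n(c)\mid c \text{ critical},\ n\geqslant1\}\subset\PP^1(\kb)$
is finite. For a transcendental $t$, the sets $f^{-n}(t)$ are the levels of a $d$-ary rooted tree $T$. Put $\Omega=k(T)$. The groups
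\[A=\Gal(\Omega/k(t))\qquad\text{and}\qquad G=\Gal(\kb\Omega/\kb(t))\lhd A\]
are the \emph{arithmetic} and \emph{geometric iterated monodromy groups} of $f$. Their invariable generation is of interest in two areas.

\vskip 3mm
(1) \emph{Generation of profinite groups}: A finitely generated profinite group need not be finitely invariably generated. For example, profinite completions of Fuchsian groups are not \cite{KLS}. The group $G$ is a quotient of the profinite fundamental group of $\PP^1\setminus P$, and it may have infinitely many nonabelian chief factors. So the property does not follow from general principles.

\vskip 3mm
(2) \emph{Arboreal Galois groups}: For $\alpha\in\PP^1(k)\setminus P$, the Galois group $A_\alpha$ of the iterated preimages of $\alpha$ embeds in $A$ as a decomposition group. Local information at a prime of $k$ determines elements of $A_\alpha$ only up to conjugacy. A proof that $A_\alpha=A$ from finitely many primes therefore calls for a form of invariable generation.

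\vskip 3mm
The earlier results concern special families. For quadratic maps $G$ is a finitely generated pro-$2$ group, so any generating set generates it invariably; see Pink \cite{Pink}. Adams and Hyde \cite{AH} treated unicritical polynomials. Hlushchanka, Lukina and Wardell \cite{HLW} treated the cubic polynomials for which each finite postcritical point has a preimage outside the critical orbits. The last two papers rely on explicit recursions for the generators of $G$. The general case is posed in \cite[Section 1.3]{HLW}.

\begin{prob}\label{pr}
Are $G$ and $A$ finitely invariably generated for every PCF rational map of degree at least $3$?
\end{prob}

Our main theorem settles Problem~\ref{pr}.

\begin{theorem}\label{main}
For every PCF rational map of degree $d\geqslant 2$ over a number field, both $G$ and $A$ are finitely invariably generated.
\end{theorem}

We deduce it from a description of the maximal subgroups. Let $\Gamma$ be $G$ or $A$. The subtree below a vertex $w$ is the preimage tree of the transcendental $w$. Restriction to this subtree therefore gives a surjection $s_w\colon\Gamma_w\to\Gamma$ from the stabilizer of $w$.

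\begin{theorem}\label{max}
Let $\Gamma\in\{G,A\}$. There is a finite set $\calm$ of maximal open subgroups of $\Gamma$ such that every maximal open subgroup $M$ of $\Gamma$ satisfies one of the following:
\begin{itemize}
\item[(1)] $M\in\calm$; or
\item[(2)] there are $n\geqslant1$ and $M_0\in\calm$ with $M_0G=\Gamma$ such that, for every vertex $w$ of level $n$, the group $s_w(M_w)$ lies in a conjugate of $M_0$.
\end{itemize}
\end{theorem}

Adams and Hyde \cite{AH} also raise the question of what the Frattini subgroup is when $G$ is not pronilpotent. The proof of Theorem~\ref{max} gives the answer.

\begin{cor}\label{frat}
The Frattini subgroups of $G$ and $A$ are open if $G$ is virtually pronilpotent, and trivial otherwise.
\end{cor}

We next apply Theorem~\ref{max} to specializations. Benedetto, Ghioca, Juul and Tucker \cite{BGJT} proved that $A_\alpha=A$ outside a thin set when the Galois group of $f(x)-t$ over $\kb(t)$ is a $p$-group. Their argument needs an open Frattini subgroup. Infinitely many $\alpha$ with $A_\alpha=A$ were found for a cubic polynomial in \cite{BFHJY} and for certain Belyi maps in \cite{BEK}. Large images for a further class of PCF polynomials were obtained in \cite{KNR}. The next theorem covers all PCF maps, although its exceptional set is only shown to have density zero, not to be thin.

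\begin{theorem}\label{spec}
The set of $\alpha\in\PP^1(k)\setminus P$ with $A_\alpha=A$ has density one in $\PP^1(k)$ ordered by height.
\end{theorem}

Two steps of our proof have parallels in the work of Chen, Du and Li \cite{CDL} on skew-product groups. In their Lemma 3.2 they pass to the kernel of a block system, and use the fact that the pointwise stabilizer of one block acts on any other block either trivially or as the full induced group. In their Lemma 4.1 they rule out diagonal subgroups of a characteristically simple group by means of Scott's lemma, an invariant partition and an element of small support. We use the latter idea in Subsection 3.3. In \cite{CDL} the first alternative comes from the classification of primitive groups with a cyclic regular subgroup. A rational map need not provide such a subgroup, and we derive a similar alternative (Proposition~\ref{zoom}) from the Riemann--Hurwitz formula. The idea of studying maximal subgroups through the maps $s_w$ goes back to Pervova \cite{Per}.

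Section 2 contains notation and auxiliary facts. Theorem~\ref{max} and Corollary~\ref{frat} are proved in Section 3, Theorem~\ref{main} in Section 4, and Theorem~\ref{spec} in Section 5.

\section{Preliminaries}
We write $|v|$ for the level of a vertex $v$ and $T_v$ for the subtree below it. The space of rays from the root is $\dT$, and $\mu$ is its uniform probability measure. For $H\leqslant A$, we denote by $H_v$ the stabilizer of $v$, by $\St_H(n)$ the kernel of the action on level $n$, and by $H'$ the derived subgroup.

The group $G$ is transitive on every level, hence on $\dT$. So an open subgroup of $G$ has finitely many orbits on $\dT$, all of them open. Every simple section of a finite quotient of $A$ is a section of the symmetric group of degree $d$.

For each vertex $x$ of level $1$, fix an automorphism $\varphi_x$ of $\overline{k(t)}$ over $\kb$ with $\varphi_x(t)=x$. For a word $v=x_1\cdots x_n$, put $\varphi_v=\varphi_{x_1}\cdots\varphi_{x_n}$ and identify $v$ with the vertex $\varphi_v(t)$. For $a\in A$, the map $\varphi_{a(v)}^{-1}a\varphi_v$ is an element of $A$ which acts on $\Omega\cap\kb$ as $a$ does. When $a\in A_v$ we call it $s_v(a)$. Thus
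\begin{equation}\label{sec}
s_v(A_v)=A,\qquad s_v(G_v)=G,\qquad s_v(a)\in aG,\qquad s_{vu}=s_u\circ s_v.
\end{equation}
The kernel $L_v$ of $s_v$ is the pointwise stabilizer of $T_v$, and it lies in $G$. If $\Gamma\in\{G,A\}$, $g\in\Gamma_v$ and $a\in\Gamma$, then $s_{a(v)}(aga^{-1})$ is conjugate to $s_v(g)$ in $\Gamma$. Hence for $N\lhd\Gamma$ the normal subgroup
\[N^{[n]}=s_v(N_v),\qquad |v|=n,\]
does not depend on $v$, and $(N^{[n]})^{[m]}=N^{[n+m]}$. For an automorphism $c$ of $T$, we write $v*c$ for the automorphism which maps $vu$ to $v\,c(u)$ and fixes all vertices outside $T_v$.

An open subgroup $H$ of $G$ corresponds to a smooth projective curve $X_H$ over $\kb$, whose genus we denote by $g(H)$. The extension $\kb(T_v)/\kb(v)$ is unramified outside $P$. In particular $G$ is finitely generated, which gives the next result for $G$.

\begin{prop}\label{small}
{\rm(\cite[Theorem 2.5 and Lemma 3.10]{BGJT})} Each of $G$ and $A$ has only finitely many open subgroups of any given index.
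\end{prop}

\begin{prop}\label{scott}
{\rm(\cite[Lemma, p.~328]{Scott})} Let $S$ be a finite direct product of finite nonabelian simple groups, and let $S_0\leqslant S$ project onto every factor. Then there is a unique partition of the set of factors such that $S_0$ is a direct product of full diagonal subgroups, one for each part.
\end{prop}

\begin{lem}\label{supp}
Let $X$ be a finite primitive group whose simple sections have order at most $c$. Then every $1\ne g\in X$ moves a proportion at least $1/(4c)$ of the points.
\end{lem}
\begin{proof}
Let $\varepsilon$ be this proportion and let $S$ be a minimal normal subgroup of $X$. We may assume that $g$ fixes a point. Then $g$ does not centralize the transitive group $S$. So some $1\ne h=[g,s]\in S$ moves a proportion at most $2\varepsilon$. If $S$ is abelian, then it is regular and $2\varepsilon\geqslant1$. Otherwise there are a simple factor $W$ of $S$ and $y\in W$ with $1\ne[h,y]\in W$, and $[h,y]$ moves a proportion at most $4\varepsilon$. The group $W$ is generated by at most $c$ conjugates of $[h,y]$, and it has no fixed point because $W\lhd S$. Hence $4c\varepsilon\geqslant1$.
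\end{proof}

Call an open normal subgroup of $G$ \emph{stable} if it is transitive on every level and contains every $L_v$.

\begin{lem}\label{stable}
Let $H$ be an open normal subgroup of $G$. Then the subgroups $H^{[n]}$ are open, form an eventually periodic sequence, and are stable for all large $n$.
\end{lem}
\begin{proof}
For $|v|=n$ we have
\[|G:H^{[n]}|=|G_v:H_vL_v|\leqslant|G_v:H_v|\leqslant|G:H|,\]
with equality throughout if and only if $L_v\leqslant H$ and $H$ is transitive on level $n$. Applying this to the groups $H^{[n]}$, we see that their indices do not increase, and that $H^{[n]}$ is stable once the index has become constant. The sequence takes finitely many values and each term determines the next, so it is eventually periodic.
\end{proof}

A subgroup of $G$ is \emph{locally normal} if its normalizer in $G$ is open.

\begin{lem}\label{fin}
Let $N$ be locally normal. The set of rays with finite $N$-orbit is clopen, and an open subgroup of $N$ fixes it pointwise.
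\end{lem}
\begin{proof}
This set is a union of orbits of the open subgroup $N_G(N)$. Choose a ray in each of these finitely many orbits. For large $n$ the group $\St_N(n)$ fixes the chosen rays. Being normal in $N_G(N)$, it fixes their orbits pointwise.
\end{proof}

The last lemma is a genus estimate of the kind used by Pakovich \cite{Pak} for fibre products of rational functions.

\begin{lem}\label{RH}
Let $J$ be open in $G$, and let $N\lhd J$ contain $L_v$ for a vertex $v$ of level $n$. If $42\,|P|\,|G:J|<d^n$, then $J/N$ is virtually abelian.
\end{lem}
\begin{proof}
Let $J_0$ be an open normal subgroup of $J$ containing $N$, and put $H=J_0\cap G_v$. Since $L_v\leqslant H$, the cover $X_H\to X_{G_v}=\PP^1$ is unramified outside $P$. So $2g(H)-2\leqslant|P|\,|G_v:H|=|P|\,|G:H|\,d^{-n}$. The Riemann--Hurwitz formula for $X_H\to X_{J_0}$ now gives
\[2g(J_0)-2\leqslant|P|\,|G:J_0|\,d^{-n}<|J:J_0|/42.\]
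As $J/J_0$ acts faithfully on $X_{J_0}$, the Hurwitz bound forces $g(J_0)\leqslant1$. Therefore $J/J_0$ has an abelian subgroup of index at most $60$. The intersection of the open subgroups of $J$ of index at most $60$ is open and has abelian image in every such $J/J_0$, hence in $J/N$.
\end{proof}

\section{Proof of Theorem~\ref{max}}
In Subsections 3.1 and 3.2 we assume that \emph{$G$ is not virtually pronilpotent}. We first examine how a locally normal subgroup, such as the pointwise stabilizer of a block, acts on small blocks. We then construct elements supported on a single block. These are applied to maximal subgroups in Subsection 3.3.

\subsection{Locally normal subgroups}

\begin{lem}\label{der}
Let $U$ be an open normal subgroup of $G$. Then $(U')^{[n]}$ is open for all large $n$. In particular, the orbits of $U'$ on $\dT$ are open.
\end{lem}
\begin{proof}
Since $(U')^{[n]}\geqslant(U^{[n]})'$, we may assume that $U$ is stable. Fix a ray $v_0,v_1,\dots$ and let $X_n$ be the curve of $U_{v_n}$. The function $v_n\colon X_n\to\PP^1$ has degree $|G:U|$ and is unramified outside $P$, so the genera of the $X_n$ are bounded. As $X_m\to X_n$ has degree $d^{m-n}$, every $X_n$ has genus at most $1$.

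There is no $n$ for which all the covers $X_m\to X_n$, $m\geqslant n$, are Galois with abelian group. Otherwise $(U_{v_n})'$ would fix our ray. Being normal in $G_{v_n}$, it would fix every ray through $v_n$, and the open subgroup $U^{[n]}$ would be abelian. Covers between curves of genus $1$ are abelian, so every $X_n$ has genus $0$.

Let $z_1,\dots,z_e$ be the points of $X_0$ above $P$. Then $U$ is generated by inertia generators $\gamma_1,\dots,\gamma_e$ over these points, with product $1$. Call $z_i$ \emph{trapped} if, for all $n$, the function $v_n$ takes a value in $P$ at every point of $X_n$ above $z_i$. The number of points of $X_n$ above a trapped point is nondecreasing and bounded, hence eventually constant. If two points were trapped, then for large $n$ each $X_m\to X_n$ would be totally ramified over two points, hence cyclic. So at most one point is trapped.

If $z_i$ is not trapped, choose $n$ and $z\in X_n$ above $z_i$ with $v_n(z)\notin P$. An inertia group over $z$ lies in $L_{v_n}$, and it is open in a $U$-conjugate of $\langle\gamma_i\rangle$. The groups $L_{v_n}$ increase with $n$. Thus for $v=v_n$ with $n$ large, the abelian group $U/U'L_v$ is generated by finitely many elements of finite order. Hence $U_v\cap U'L_v=(U')_vL_v$ is open in $G_v$. Its image under $s_v$ is $(U')^{[n]}$.
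\end{proof}

The next proposition and Lemma~\ref{fin} together show that, on a sufficiently small block, a locally normal subgroup induces either a finite group or an open subgroup of $G$.

\begin{prop}\label{zoom}
Let $N$ be locally normal and let $\xi\in\dT$ have infinite $N$-orbit. Then $s_v(N_v)$ is open in $G$ for all vertices $v$ far enough along $\xi$.
\end{prop}
\begin{proof}
After passing to an open subgroup of $N$, we have $N\lhd H$ for an open normal subgroup $H$ of $G$. If $\xi=u\eta$, we may replace $(N,H,\xi)$ by $(s_u(N_u),H^{[|u|]},\eta)$. So by Lemma~\ref{stable} we may assume that $H$ is stable.

Let $v$ be the vertex of level $n$ on $\xi$ and put $J=NH_v$. Then $NL_v\lhd J$, and
$|G:J|=|G:H|\,d^n/|N:N_v|$, where $|N:N_v|\to\infty$. For large $n$, Lemma~\ref{RH} shows that
\[J/NL_v\cong H_v/N_vL_v\cong H^{[n]}/s_v(N_v)\]
is virtually abelian. So $s_v(N_v)\geqslant U'$ for some open normal subgroup $U$ of $G$, and Lemma~\ref{der} completes the proof.
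\end{proof}

\begin{cor}\label{norm}
\begin{itemize}
\item[(1)] If a ray has infinite orbit under each of two locally normal subgroups, then it has infinite orbit under their intersection.
\item[(2)] Let $N\lhd G$ be infinite. Then $N^{[n]}$ is open for large $n$. Consequently $N$ has finitely many orbits on $\dT$, $N$ is not virtually pronilpotent, and $N'$ is infinite. Moreover, $G/N$ is virtually nilpotent.
\end{itemize}
\end{cor}
\begin{proof}
(1) Call the subgroups $N_1$ and $N_2$. After passing to open subgroups, we may assume that both are normal in one open subgroup of $G$. Then $[N_1,N_2]\leqslant N_1\cap N_2$. For $v$ far along the ray, both groups $s_v((N_i)_v)$ contain an open normal subgroup $U$ of $G$. So $s_v((N_1\cap N_2)_v)\geqslant U'$, and Lemma~\ref{der} applies.

(2) By Lemma~\ref{fin}, $N$ has an infinite orbit, so $N^{[n]}$ is open for large $n$. This gives the next two assertions. If $N'$ were finite, $N$ would be virtually abelian; so $N'$ is infinite.

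Fix a large $n$ and put $N_1=\St_N(n)$. The subgroup $U=s_v(N_1)$, where $|v|=n$, is open and independent of $v$. Let $H$ be the open subgroup of all $g\in\St_G(n)$ with $s_v(g)\in U$ for every $v$ of level $n$. Each of the $d^n$ normal subgroups $H\cap L_v$ of $H$ maps onto $H/N_1$. Their iterated commutator lies in their intersection, which is trivial. Hence $H/N_1$ is nilpotent.
\end{proof}

\subsection{Elements supported on one block}

\begin{prop}\label{branch}
There is an infinite subgroup $K\leqslant G$, normal in $A$, such that $v*K\leqslant K$ for every vertex $v$.
\end{prop}
\begin{proof}
For a clopen set $V\subseteq\dT$, let $L(V)$ be its pointwise stabilizer in $G$, which is locally normal. Let $D(V)\supseteq V$ be the clopen set of rays with finite $L(V)$-orbit. Call $V$ \emph{saturated} if $D(V)=V$. The argument has four steps, the first modelled on Wilson's structure lattice \cite{Wil}.

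\vskip 3mm
(i) \emph{The saturated sets form a $G$-invariant Boolean algebra.}
\vskip 3mm

The operator $D$ is monotone and commutes with $G$. By Lemma~\ref{fin}, $L(D(V))$ is open in $L(V)$, so $D(V)$ is saturated. By Corollary~\ref{norm}(1), $D(V_1\cup V_2)=D(V_1)\cup D(V_2)$. So finite unions and intersections of saturated sets are saturated.

Let $V\ne\emptyset$ be saturated. It has finitely many $G$-translates. Let $W(\xi)$ be the intersection of those which contain $\xi$. The clopen sets $W(\xi)$ are translates of one another, so they have equal measure. If $\eta\in W(\xi)$, then $W(\eta)\subseteq W(\xi)$, and hence $W(\eta)=W(\xi)$. Thus these sets form a finite partition of $\dT$ into saturated sets, and $V$ is a union of parts. So $\dT\setminus V$ is saturated.

Write $\xi\sim\eta$ if no saturated set separates $\xi$ from $\eta$. Equivalently, $\eta\in D(V)$ for every clopen $V\ni\xi$. A class which misses a clopen set $V$ is separated from $V$ by a saturated set, by compactness. So $D(V)$ is the union of the classes which meet $V$.

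Let $Q=\dT/{\sim}$, a transitive profinite $G$-space, and keep the letter $\mu$ for the image measure. Let $Q_v$ be the image of $v\dT$, the set of rays through $v$. Let $b$ be the number of vertices $x$ of level $1$ for which a given class meets $x\dT$, and put $\lambda=b/d$.

\vskip 3mm
(ii) \emph{We have $v\xi\sim v\eta$ if and only if $\xi\sim\eta$. Moreover $\mu(Q_v)=\lambda^{|v|}$ and $\lambda<1$.}
\vskip 3mm

For $V\ne\emptyset$, the group $L(vV)$ is the full preimage of $L(V)$ under $s_v$. Hence $D(vV)\cap v\dT=vD(V)$, which gives the first assertion. By induction, each point of $Q$ lies in exactly $b^n$ of the $d^n$ sets $Q_v$ with $|v|=n$. This gives the second.

If $b=d$, a class is closed and dense, so $D(v\dT)=\dT$ for all $v$. Then each $L_v$ is finite by Lemma~\ref{fin}. The groups $L_v$ of a fixed level generate a finite normal subgroup of $G$, by Dietzmann's lemma. Lemma~\ref{RH} with $J=G$ now shows that $G$ is virtually abelian, a contradiction. So $\lambda<1$, and points of $Q$ have measure zero.

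\vskip 3mm
Let $R_v\lhd G_v$ consist of the elements of $G_v$ which fix $Q\setminus Q_v$ pointwise. The group $K_n=s_v(R_v)$ is normal in $G$ and depends only on $n=|v|$. Put $K=\bigcap_nK_n$.

\vskip 3mm
(iii) \emph{The group $K$ is infinite.}
\vskip 3mm

The set $V=\dT\setminus D(v\dT)$ is saturated. So the subgroup $L(V)_v$ of $R_v$ has infinite orbits on $v\dT$, and every $K_n$ is infinite.

Let $|x|=1$ and $|v|=n$. By (ii), $\xi\mapsto x\xi$ induces a bijection $Q\to Q_x$ which takes $Q_v$ to $Q_{xv}$. Thus $R_{xv}=\{g\in R_x\mid s_x(g)\in R_v\}$, and $K_{n+1}=s_v(K_1\cap R_v)$. Since $(K_1)_v$ and $R_v$ are both normal in $G_v$, we obtain
\[[K_1^{[n]},K_n]\leqslant K_{n+1}\leqslant K_n.\]
By Corollary~\ref{norm}(2) and Lemma~\ref{stable}, there are $m$ and an open subgroup $U$ with $U\leqslant K_1^{[n]}$ for all $n\geqslant m$. The $(j+1)$-th term of the lower central series of $Y=U\cap K_m$ then lies in $K_{m+j}$. So $Y/(Y\cap K)$ is pronilpotent. If $K$ were finite, $K_m$ would be virtually pronilpotent, contrary to Corollary~\ref{norm}(2).

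\vskip 3mm
(iv) \emph{We have $b=1$.}
\vskip 3mm

Fix a ray $v_0,v_1,\dots$ with class $q$. Choose open subgroups $G=J_0>J_1>\cdots$, each maximal in the preceding one, whose intersection is $G_q$. The sets $B_i=J_iq$ are blocks of $G$ on $Q$, with $\mu(B_i)=|G:J_i|^{-1}$.

Let $\kappa$ be the number of orbits of $K$ on $\dT$, which is finite by (iii) and Corollary~\ref{norm}(2). The group $R_{v_n}$ has at most $\kappa$ orbits on $Q_{v_n}$, and $G_{v_n}$ permutes them transitively. So the $R_{v_n}$-orbit of $q$ has measure at least $\lambda^n/\kappa$. In particular there is a largest $i=i(n)$ with $R_{v_n}\leqslant J_i$.

Take $g\in R_{v_n}\setminus J_{i+1}$. The group $J_i$ acts primitively on the translates of $B_{i+1}$ inside $B_i$. Every translate moved by $g$ lies in $Q_{v_n}$, and $B_{i+1}$ is one of these. With Lemma~\ref{supp} we get
\[B_{i(n)+1}\subseteq Q_{v_n},\qquad \lambda^n/\kappa\leqslant\mu(B_{i(n)})\leqslant4\,d!\,\lambda^n.\]
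Fix $r$ with $4\,d!\,\lambda^r<1/\kappa$, and put $j=i(n+r)$. Then $j>i(n)$, so $B_j\subseteq Q_{v_n}$. Hence $L_{v_n}$ lies in the kernel of $J_j$ on $B_j$. Also $|G:J_j|\leqslant\kappa\lambda^{-r}(d/b)^n$.

Suppose $b>1$. For large $n$, Lemma~\ref{RH} shows that $J_j$ induces a virtually abelian group on $B_j$. So $U'$ fixes $q$ for some open normal subgroup $U$ of $G$. This is impossible, since the orbits of $U'$ on $\dT$ are open and $\mu(q)=0$.

\vskip 3mm
By (iv), $Q=\dT$. So $R_v$ is the group of all elements of $G$ supported on $T_v$. It is normal in $A_v$, and therefore $K\lhd A$. For $c\in K$ and any vertices $u,v$, we have $u*(v*c)=(uv)*c\in R_u$. Hence $v*c\in K_{|u|}$ for all $u$, that is, $v*c\in K$.
\end{proof}

\subsection{Maximal subgroups}
We now drop the assumption on $G$. The first lemma takes care of the constant field.

\begin{lem}\label{const}
Let $N\leqslant G$ be normal in $A$. Suppose that $G/N$ is virtually pronilpotent and that $x*N\leqslant N$ for all $x$ of level $1$. Then $A/N$ is virtually pronilpotent, and only finitely many maximal open subgroups of $G$ or of $A$ contain $N$.
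\end{lem}
\begin{proof}
Choose an open subgroup $U\geqslant N$ of $G$, normal in $A$, with $U/N$ pronilpotent. Choose an open normal subgroup $V$ of $A$ with $V\cap G\leqslant U$. Put
\[Y=\{y\in\St_V(1)\mid s_x(y)\in V\text{ for all }x\text{ of level }1\},\]
an open normal subgroup of $A$. For $y\in Y$ we have $y^{-1}s_x(y)\in V\cap G$ by \eqref{sec}. So $s_x(Y)\leqslant YU$.

Let $N_n=N\St_A(n)$. We show by induction that the image of $YU$ in $A/N_n$ is nilpotent, the case $n=0$ being trivial. By the inductive hypothesis, the homomorphism $Y\to(A/N_n)^d$ given by the maps $s_x$ has nilpotent image. Its kernel lies in $(\prod_xx*N)\St_A(n+1)\leqslant N_{n+1}$. So $Y$ has nilpotent image in $A/N_{n+1}$. So does $U$, and hence $YU$ by Fitting's theorem. Thus $YU/N$ is pronilpotent.

Now let $\Gamma\in\{G,A\}$, and let $H/N$ be an open normal pronilpotent subgroup of $\Gamma/N$. In a primitive action of $\Gamma/N$ on a finite set, the image of $H$ is trivial or an elementary abelian $p$-group with $p\leqslant d$. So every maximal open subgroup containing $N$ contains the intersection of the open subgroups of $H$ of index at most $d$. This intersection is open by Proposition~\ref{small}.
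\end{proof}

\begin{proof}[Proof of Theorem~\ref{max}]
If $G$ is virtually pronilpotent, Lemma~\ref{const} with $N=1$ lets us take for $\calm$ the set of all maximal open subgroups. So assume that it is not, and take $K$ from Proposition~\ref{branch}. Put
\[K^{(m)}=\prod_{|v|=m}v*K,\]
a normal subgroup of $A$ contained in $\St_G(m)$. As $1\ne K\lhd G$, there is $r\geqslant1$ such that $K$ fixes no vertex of level $r$. Put $N=(K^{(r+1)})'$. Then $x*N\leqslant N$ for $|x|=1$, and $G/N$ is virtually nilpotent by Corollary~\ref{norm}(2). Let $\calm$ be the set of maximal open subgroups of $\Gamma$ containing $N$. It is finite by Lemma~\ref{const}.

Let $M\notin\calm$, and use bars for images in the primitive action on $\Delta=\Gamma/M$. Let $m$ be the largest integer for which $\overline{K^{(m)}}$ is nonabelian. Then $m\geqslant r+1$. Let $S$ be a minimal normal subgroup of $\overline\Gamma$ inside $\overline{K^{(m)}}$. It is transitive on $\Delta$. For $|v|=m$ put $S_v=[S,\overline{v*K}]$, a normal subgroup of $S$ contained in $\overline{v*K}$. Finally, let $w$ be a vertex of level $n=m-r\geqslant1$.

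\vskip 3mm
(i) \emph{$S$ is the direct product of the groups $S_v$.}
\vskip 3mm

If $\overline{K^{(m)}}$ centralized $S$, then $S$ would be abelian, regular and self-centralizing, and $\overline{K^{(m)}}=S$ would be abelian. By minimality of $S$, we therefore have $[S,\overline{K^{(m)}}]=S$ and $C_S(\overline{K^{(m)}})=1$. The first equality shows that the $S_v$ generate $S$. The intersection of $S_v$ with the product of the other $S_u$ commutes with every $\overline{u*K}$, including $\overline{v*K}$. It is trivial by the second equality. Since $\Gamma$ permutes the $S_v$ transitively, none of them is trivial.

\vskip 3mm
(ii) \emph{$L_w$ is intransitive on $\Delta$.}
\vskip 3mm

Suppose the contrary. Write $S=S_1\times S_2$, where $S_1$ is the product of the $S_v$ with $v$ below $w$ and $S_2$ is the product of the others. The group $\Gamma_w$ acts on the set $\Delta_1$ of orbits of $S_2$, and both $S_1$ and $L_w$ are transitive on $\Delta_1$. Since $w*K$ commutes with $L_w$, it induces a semiregular group on $\Delta_1$. Since $S_1\leqslant\overline{w*K}$, this is exactly the group induced by $S_1$.

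For any $v$ of level $m$ below $w$, there is $c\in w*K$ with $c(v)\ne v$. On $\Delta_1$ the element $c$ acts like an element of $S_1$, and $S_1$ normalizes $S_v$. Hence $S_v$ and $S_{c(v)}$ induce the same group on $\Delta_1$. If $S$ is abelian, this contradicts the fact that $S_1$ is regular on $\Delta_1$.

So $S$ is a nonabelian characteristically simple group. As $S_v$ is perfect and commutes with $S_{c(v)}$, it acts trivially on $\Delta_1$. Hence $|\Delta_1|=1$, which means that $S_0=S\cap\overline M$ projects onto $S_1$. Since $\overline\Gamma=S\overline M$, the group $\overline M$ is transitive on the simple factors of $S$. It normalizes $S_0$, so $S_0$ projects onto every simple factor.

The partition given by Proposition~\ref{scott} is invariant under $\overline M$, hence under $\overline\Gamma$. Its parts have a common size, which exceeds $1$ because $S_0\ne S$. No part contains two factors of $S_1$, because $S_0$ projects onto $S_1$. So the part containing a given factor $W_1$ of $S_v$ also contains a factor $W_2$ of $S_2$. The element $c$ centralizes $W_2$ and therefore preserves this part. But it moves $W_1$ to another factor of $S_1$, a contradiction.

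\vskip 3mm
(iii) \emph{$M$ satisfies (2).}
\vskip 3mm

The subgroup $K^{(m)}$ of $\Gamma_w$ is transitive on $\Delta$, so $\Gamma_w=M_wK^{(m)}$. Hence $s_w(M_w)G=\Gamma$. By (ii), $M_wL_w\ne\Gamma_w$, so $s_w(M_w)$ lies in a maximal open subgroup $M_0$ of $\Gamma$. By the choice of $m$ we have $(K^{(m+1)})'\leqslant M_w$, and $s_w$ maps this subgroup onto $N$. Thus $M_0\in\calm$. Finally $\Gamma=MK^{(m)}$, so $M$ is transitive on level $n$. The groups $s_w(M_w)$ with $|w|=n$ are therefore conjugate in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{frat}]
The first case follows from Lemma~\ref{const} with $N=1$. In the second case, suppose that an element $g$ of the Frattini subgroup $\Phi$ of $\Gamma$ moves a vertex $v$. For $a,c\in K$ we have $v*[a,c]=[[g,v*a],v*c]\in\Phi$. Since $\Phi$ is pronilpotent, so is $K'$. This contradicts Corollary~\ref{norm}(2).
\end{proof}

\section{Proof of Theorem~\ref{main}}
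Let $\Gamma\in\{G,A\}$. For a nonempty clopen subset $C$ of $\Gamma$ which is closed under conjugation, put
\[C_n=\{g\in\Gamma\mid g\in\Gamma_w\text{ and }s_w(g)\in C\text{ for some }w\text{ of level }n\}.\]
Each $C_n$ is nonempty, clopen and closed under conjugation. Theorem~\ref{max} leaves one condition for each level, and the next lemma meets all of these with finitely many elements.

\begin{lem}\label{cover}
Suppose that $G$ is not virtually pronilpotent. Then some finite subset of $\Gamma$ meets every $C_n$, $n\geqslant0$.
\end{lem}
\begin{proof}
Take $K$ from Proposition~\ref{branch}. By Corollary~\ref{norm}(2) and Lemma~\ref{stable}, there are $r,e\geqslant1$ such that $E=K^{[r]}$ is stable and $E^{[e]}=E$. Note that $E\lhd A$. Choose $\ell$ such that $C$ is a union of cosets of $\St_\Gamma(\ell)$. Then $C_n$ is a union of cosets of $\St_\Gamma(n+\ell)$.

The definition of $E$ gives the following rule.
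\begin{itemize}
\item[$(*)$] Let $g\in\Gamma$ fix $vu$, where $|u|=r$, and let $h\in s_{vu}(g)E$. Then some $g_1\in g(v*K)$ fixes $vu$ and satisfies $s_{vu}(g_1)=h$.
\end{itemize}
Since $E$ is transitive on $\dT$, we can in particular arrange that $g_1$ fixes a ray.

\vskip 3mm
(i) \emph{Some $C_n$ contains an element which fixes a ray.}
\vskip 3mm

Suppose not. Let $n\geqslant r$, let $g\in C_n$, and let $w$ be a vertex as in the definition of $C_n$. Suppose that $g$ fixes a vertex $vu$ with $|u|=r$, where either $|v|=n+\ell$, or $|v|=n-r$ and $v$ is not an ancestor of $w$. In both cases $g(v*K)\subseteq C_n$, and $(*)$ gives a contradiction.

So $g$ fixes no vertex of level $n+\ell+r$. It follows that the sets $C_{j(\ell+r)}$, $j\geqslant1$, are pairwise disjoint. Also $g$ fixes at most $d^r$ vertices of level $n$. If $\nu$ is the Haar probability measure on $\Gamma$, this gives
\[d^r\nu(C_n)\geqslant\sum_{|w|=n}\nu\bigl(s_w^{-1}(C)\bigr)=\nu(C)>0\]
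for all $n\geqslant r$. These two conclusions are incompatible.

\vskip 3mm
(ii) \emph{There are $n\geqslant0$ and $m\geqslant1$ such that $\bigcap_{j\geqslant0}C_{n+jm}\ne\emptyset$.}
\vskip 3mm

Fix a vertex $x$ of level $1$. By (i) and conjugation, some $g\in C_n$ fixes the ray $xxx\cdots$. Put $y=x^e$. Since $E$ is stable and $E^{[e]}=E$, both the inclusion and $s_y$ induce isomorphisms $\Gamma_y/E_y\to\Gamma/E$. So $\Gamma/E$ has an automorphism $\theta$ with $\theta(hE)=s_y(h)E$ for all $h\in\Gamma_y$. By \eqref{sec}, $\theta$ permutes the finite set $gG/E$. Hence there is a multiple $m$ of $e$ with $m>n+\ell+r$ and $s_{x^m}(g)\in gE$.

Put $v=x^{m-r}$. The group $v*K$ lies in $L_{v'}$ for any other vertex $v'$ of the same level, hence in $E$. It also lies in $\St_\Gamma(n+\ell)$. Thus $g(v*K)\subseteq gE\cap C_n$. Starting from $g_0=g$, we can therefore use $(*)$ repeatedly to find $g_{i+1}\in g(v*K)$ which fixes $x^m$ and satisfies $s_{x^m}(g_{i+1})=g_i$. By induction $g_i\in C_{n+jm}$ for $0\leqslant j\leqslant i$, and (ii) follows by compactness.

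\vskip 3mm
Let $h$ lie in the intersection in (ii). For $0\leqslant i<m$, a preimage of $h$ under $s_{x^i}$ lies in $C_{n+i+jm}$ for all $j\geqslant0$. These $m$ elements, together with one element from each of $C_0,\dots,C_{n-1}$, form the required set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $M_0\in\calm$, let $C(M_0)$ be the set of elements of $\Gamma$ which lie in no conjugate of $M_0$. It is clopen and closed under conjugation. It is nonempty by Jordan's theorem on fixed-point-free elements.

If $G$ is virtually pronilpotent, then $\calm$ contains all maximal open subgroups, and one element from each $C(M_0)$ suffices. Otherwise, Lemma~\ref{cover} provides a finite set $\Sigma$ which meets $C(M_0)_n$ for all $M_0\in\calm$ and all $n\geqslant0$. Let $M$ be a maximal open subgroup. By Theorem~\ref{max}, there are $M_0\in\calm$ and $n\geqslant0$ with $M\cap C(M_0)_n=\emptyset$. As $C(M_0)_n$ is closed under conjugation, $M$ misses the conjugacy class of an element of $\Sigma$. So $\Sigma$ invariably generates $\Gamma$.
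\end{proof}

\section{Proof of Theorem~\ref{spec}}
Here the elements constructed in Section 4 are replaced by Frobenius elements at preperiodic points. We use the following consequence of the Weierstrass preparation theorem and Eisenstein's criterion.
\begin{itemize}
\item[(E)] A series in $\ZZ_p[[z]]$ which is nonzero modulo $p$, and whose constant term has valuation $1$, has a zero in the maximal ideal of a totally ramified finite extension of $\QQ_p$.
\end{itemize}
The trivial extension counts as totally ramified. The quotient $\Psi$ in the next proof is of the kind considered by Lubin \cite{Lub}.

\begin{lem}\label{lift}
Let $p\geqslant5$, and let $\phi\in\QQ_p(x)$ have degree at least $2$ and good reduction. Then every periodic point of the reduced map in $\PP^1(\FF_p)$ lifts to a periodic point of $\phi$ over a totally ramified finite extension of $\QQ_p$.
\end{lem}
\begin{proof}
Move the point to $0$ by an element of $\PGL_2(\ZZ_p)$. A suitable iterate of $\phi$ is then a series $F(z)=pb+a_1z+a_2z^2+\cdots$ with $b,a_i\in\ZZ_p$. If $a_1\not\equiv1\pmod p$, Hensel's lemma gives a fixed point of $F$ in $p\ZZ_p$. So let $a_1=1+pc$ with $c\in\ZZ_p$.

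Put $F[y,z]=(F(y)-F(z))/(y-z)\in\ZZ_p[[y,z]]$. Telescoping gives $F^p(z)-z=(F(z)-z)\Psi(z)$, where
\[\Psi(z)=\sum_{i=0}^{p-1}\prod_{j=0}^{i-1}F[F^{j+1}(z),F^j(z)]\in\ZZ_p[[z]].\]
Modulo $p^2$ we have $F^j(0)\equiv jpb$, and so $F[F^{j+1}(0),F^j(0)]\equiv1+p(c+(2j+1)a_2b)$. As $p\geqslant5$,
\[\Psi(0)\equiv\sum_{i=0}^{p-1}\bigl(1+p(ci+a_2bi^2)\bigr)\equiv p\pmod{p^2}.\]
The series $\Psi$ is nonzero modulo $p$, because no iterate of the reduced map is the identity. Now apply (E) to $\Psi$.
\end{proof}

\begin{lem}\label{prep}
Let $h(t,y)\in k[t,y]$ be monic of degree at least $2$ in $y$ and irreducible over $\kb(t)$. Then there is a preperiodic point $\delta\in\kb$ of $f$ such that $h(\delta,y)$ is separable and some element of its Galois group over $k(\delta)$ fixes no root.
\end{lem}
\begin{proof}
The finite set $f^{-1}(P)$ consists of preperiodic points and contains the critical points. Let $k_1\supseteq k$ be a number field over which its points are rational. By Hilbert's irreducibility theorem, $h(t_0,y)$ is irreducible over $k_1$ for some $t_0\in k_1$. By the theorems of Jordan and Chebotarev, there are infinitely many primes of $k_1$, with completions of the form $\QQ_p$, modulo which $h(t_0,y)$ is separable and has no root. Choose one with $p\geqslant5$ at which $t_0$ and $h$ are integral and $f$ has good separable reduction. The critical points of the reduced map are then reductions of critical points of $f$.

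Follow the orbit of $t_0$ in $\PP^1(\FF_p)$ until it first reaches a periodic point or the reduction of a point of $f^{-1}(P)$. By Lemma~\ref{lift} in the first case, and trivially in the second, this point lifts to a preperiodic point over a totally ramified extension of $\QQ_p$. The earlier points of the orbit are not critical, so Hensel's lemma lifts them one after another over the same field. We obtain a preperiodic point $\delta\equiv t_0$ in a local field with residue field $\FF_p$. The Frobenius element over this field fixes no root of $h(\delta,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spec}]
Take $\calm$ from Theorem~\ref{max} with $\Gamma=A$, and let $M_0\in\calm$ satisfy $M_0G=A$. The fixed field of $M_0$ is generated over $k(t)$ by a root of a polynomial $h$ as in Lemma~\ref{prep}. Let $\delta$ be the point given by that lemma.

Consider the primes of $k(\delta)$, with completions of the form $\QQ_q$, at which $f$ has good reduction, $\delta$ and $h$ are integral, and $h(\delta,y)$ has no root in the residue field. They have positive density, by Chebotarev's theorem. Keeping one of them above each rational prime $q$ that occurs, we get a set $\mathcal Q$ over which $\sum1/q$ diverges.

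Let $\gamma$ be a point of the finite set $\{f^n(\delta)\mid n\geqslant0\}$. Say that $\alpha\in\PP^1(k)$ \emph{touches} $\gamma$ at a prime of $\mathcal Q$ if $\alpha$ and $\gamma$ have the same image in $\PP^1(\ZZ/q)$ but different images in $\PP^1(\ZZ/q^2)$. This condition selects a proportion $(q-1)/(q^2+q)$ of $\PP^1(\ZZ/q^2)$. For every nonzero ideal $\mathfrak a$ of the ring of integers $\mathcal O_k$, the points of $\PP^1(k)$ ordered by height are equidistributed in $\PP^1(\mathcal O_k/\mathfrak a)$; see \cite{Pey}. Hence the points which touch $\gamma$ at no prime of $\mathcal Q$ have density zero. There are only finitely many pairs $(M_0,\gamma)$. So it suffices to prove $A_\alpha=A$ when $\alpha\notin P$ and, for each pair, $\alpha$ touches $\gamma$ at some prime of the corresponding set $\mathcal Q$.

Suppose that $A_\alpha$ lies in a maximal open subgroup $M$. A decomposition group at a $k$-rational point maps onto $A/G$, so $MG=A$. By Theorem~\ref{max}, there are $n\geqslant0$ and $M_0\in\calm$ with $M_0G=A$ such that, for every $w$ of level $n$, the group $M_w$ fixes a root of $h(w,y)$ in $\Omega$. Here $h$ is the polynomial attached to $M_0$. Specialization at $t=\alpha$ identifies level $n$ with $f^{-n}(\alpha)$, compatibly with $A_\alpha$. Therefore $h(\beta,y)$ has a root in $k(\beta)$ for every finite $\beta\in f^{-n}(\alpha)$.

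On the other hand, $\alpha$ touches $\gamma=f^n(\delta)$ at some prime of $\mathcal Q$. In coordinates over $\ZZ_q$ centred at $\delta$ and at $\gamma$, the map $f^n$ is a series in $z\ZZ_q[[z]]$ which is nonzero modulo $q$, and the coordinate of $\alpha$ has valuation $1$. By (E), there is $\beta\equiv\delta$ in a totally ramified extension of $\QQ_q$ with $f^n(\beta)=\alpha$. A root of $h(\beta,y)$ in $k(\beta)$ reduces to a root of $h(\delta,y)$ in $\FF_q$. This contradicts the definition of $\mathcal Q$, and so $A_\alpha=A$.
\end{proof}

\end{document}
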